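\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{innercthm}{Theorem}
\newenvironment{cthm}[1]{\renewcommand\theinnercthm{#1}\innercthm}{\endinnercthm}

\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A Denjoy theorem in every genus]{Wandering intervals in critical extensions of interval exchange maps: a Denjoy theorem in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a Lebesgue typical interval exchange map, or one of bounded type. We prove that a generalized interval exchange map which is semi-conjugate with $T$, and has critical points of order greater than two at its discontinuities, is conjugate with $T$. The condition on the order does not depend on the genus. Such maps arise from surface flows with sufficiently dissipative saddles. The proof goes through real a priori bounds, and also covers Cherry flows of higher genus. In the opposite direction, we show that wandering intervals persist over many self-similar maps when the orders are close to one.
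\end{abstract}

\maketitle

\section{Introduction}

A circle diffeomorphism with irrational rotation number is conjugate with a rotation unless it has a wandering interval. Denjoy \cite{Den} showed that there is no such interval in class $C^2$. Yoccoz \cite{Yoc} extended this theorem to smooth homeomorphisms with non-flat critical points. His proof uses cross-ratios, which also underlie the a priori bounds of Herman and \'Swi\k{a}tek (see \cite{Swi}).
\smallbreak

For flows on surfaces of higher genus, rotations are replaced by interval exchange maps. An \emph{interval exchange map} (i.e.m.)\ is a bijection $T$ of $[0,1)$ given by $T(\xi)=\xi+\delta_a$ on each interval of a finite partition $(I_a;a\in\A)$. We always assume that its permutation is irreducible and that it has no connections (see Section~\ref{sec:prelim}).

An \emph{extension} $f$ of $T$ consists of increasing homeomorphisms $f\colon J_a\to J'_a$ between closed subintervals of $[0,1]$, together with a continuous nondecreasing map $h\colon[0,1]\to[0,1]$, such that
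$$h(J_a)=\overline{I_a}\qquad\text{and}\qquad h\circ f=h+\delta_a\ \text{ on } J_a .$$
We require that the $J'_a$ tile $[0,1]$ and that $0,1\in\bigcup_a J_a$. The components of $[0,1]\setminus\bigcup_aJ_a$ are called \emph{holes}. The main case is that of an extension without holes, which is a generalized i.e.m.\ semi-conjugate with $T$. Holes are the flat pieces of Cherry flows, that is, they are made of orbits which go to a sink. An open interval is \emph{wandering} if each of its forward iterates lies in some $J_a$. Such an interval is collapsed by $h$, and its iterates are pairwise disjoint.
\smallbreak

In genus at least two, Denjoy's theorem fails even for affine extensions. The first affine counterexample is due to Levitt \cite{Lev}. Camelier and Guti\'errez \cite{CG} gave one over a self-similar i.e.m., and their method was developed by Cobo \cite{Cob}. Bressaud, Hubert and Maass \cite{BHM} obtained wandering intervals whenever the expansion factor of a self-similar i.e.m.\ has another real Galois conjugate greater than one. Cobo, Guti\'errez-Romo and Maass \cite{CGM} treated non-real eigenvalues under a unique representation property, which they verified for the cubic Arnoux-Yoccoz map. Marmi, Moussa and Yoccoz \cite{MMY} proved that almost every i.e.m.\ of genus at least two has an affine extension with wandering intervals. In genus two, Ghazouani and Ulcigrai \cite{GU} showed that the phenomenon persists for smooth extensions whose renormalizations diverge.

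In all these works the derivative of $f$ is bounded away from zero and infinity. For a flow, this means that the divergence vanishes at the saddles, which is not a generic property. The passage near a linearizable saddle with eigenvalues $-\mu<0<\lambda$ behaves like $x\mapsto x^{\mu/\lambda}$. For Cherry flows on the torus, wandering intervals of such return maps were studied by Martens, van Strien, de Melo and Mendes \cite{MSMM}. Their geometry was studied by Graczyk, Jonker, \'Swi\k{a}tek, Tangerman and Veerman \cite{GJSTV} and by Palmisano \cite{Pal}. In higher genus, Marchese and Palmisano \cite{MP1,MP2} have constructed extensions with prescribed combinatorics. To our knowledge, neither a Denjoy theorem nor a priori bounds were available for critical extensions in higher genus.
\smallbreak

In this article we show that dissipation restores Denjoy's theorem. An \emph{end} of $f$ is an endpoint $e$ of a specified interval $J_a$. It is \emph{inner} if $e\neq0,1$. We assume throughout that $f$ is $C^3$ with $f'>0$ in the interior of each $J_a$, and that near each end
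$$|f(x)-f(e)|=\psi_e\bigl(\phi_e(|x-e|)^{\kappa_e}\bigr),$$
where $\phi_e,\psi_e$ are germs of increasing $C^3$ diffeomorphisms fixing $0$. The real number $\kappa_e\geq1$ is the \emph{order} of $f$ at $e$. Our hypothesis on $T$ is a Diophantine condition (D), given in Definition~\ref{def:D}. For every irreducible permutation, it holds for Lebesgue almost every length vector. It also holds for every map of bounded type, and in particular for every map that is periodic under Rauzy-Veech renormalization.

\begin{cthm}{A}\label{thm:A}
Let $T$ be an i.e.m.\ satisfying \textup{(D)}, and let $f$ be an extension of $T$ whose order at every inner end is greater than $2$. Then $f$ has no wandering intervals. If $f$ has no holes, then it is conjugate with $T$.
\end{cthm}

There is no condition on the slopes of $f$, and the orders at different ends need not be related. The proof rests on a priori bounds. For an end $e$ of $J_a$, let $u_e(s)$ be the length of $\{x\in J_a;\ |h(x)-h(e)|\le s\}$.

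\begin{cthm}{B}\label{thm:B}
Under the hypotheses of Theorem~\ref{thm:A}, there is $C>1$ such that $s^{C}\le u_e(s)\le s^{1/C}$ for every inner end $e$ and all small $s>0$. If $T$ is of bounded type, then moreover
\begin{equation}\label{eq:doubling}
1+\frac1C\le\frac{u_e(2s)}{u_e(s)}\le C,
\end{equation}
and $h$ is H\"older continuous.
\end{cthm}

The number $2$ is optimal in Theorem~\ref{thm:B}. Indeed, \eqref{eq:doubling} fails for circle maps with one flat piece and order in $(1,2]$, by \cite{GJSTV}. Our last result shows that in Theorem~\ref{thm:A} the number $2$ cannot be replaced by $1$.

\begin{cthm}{C}\label{thm:C}
Let $T$ be periodic under Rauzy-Veech renormalization, with matrix $M$ and Perron-Frobenius eigenvalue $\theta$. Assume that $\theta$ has a Galois conjugate $\beta\in(1,\theta)$, and that the remaining eigenvalues of $M$ have modulus less than $\beta$. Then there is $\eta>0$ such that, for any choice of orders in $[1,1+\eta]$, the map $T$ has an extension with these orders, without holes, and with wandering intervals.
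\end{cthm}

The first hypothesis of Theorem~\ref{thm:C} is that of \cite{BHM}, and in genus two it implies the second. Over these maps, the validity of Denjoy's theorem therefore depends on the orders. We do not locate the transition between $1$ and $2$. We also leave open whether orders greater than $1$ suffice for almost every $T$.
\medbreak

Section~\ref{sec:strategy} describes the method, and Section~\ref{sec:prelim} contains the definitions and the classical tools. In Section~\ref{sec:balance} we compute the total cross-ratio distortion at a fixed scale. In Section~\ref{sec:liouville} we control the geometry at good scales. Theorems~\ref{thm:B}, \ref{thm:A} and~\ref{thm:C} are proved in Sections~\ref{sec:bounds}, \ref{sec:main} and~\ref{sec:example} respectively.

\section{Strategy}\label{sec:strategy}

Let $\nu$ be the image of Lebesgue measure by $h$. A wandering interval gives an atom of $\nu$. In \cite{CG,Cob,BHM,CGM}, atoms are produced from Birkhoff sums of $\log f'$ that grow like a power of time. We do not try to estimate these sums. Instead we study the \emph{depth} of the critical points,
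$$D(s)=-\sum_{e\text{ inner}}\log u_e(s),$$
which is a nonincreasing function of $s$. Let $\kappa$ be the least order of an inner end.

Since $T$ is a piecewise translation, it permutes the intervals of length $r$, except for those that meet a discontinuity. The cross-ratio distortion of $f$, integrated over these intervals, thus reduces to boundary terms. Their size is essentially at most $\int_0^rD$. On the other hand, when $D$ grows fast, the intervals near the critical points alone contribute about $(\kappa-1)\int_0^rD$. These two facts are incompatible if $\kappa>2$.

To obtain a priori bounds we apply this argument to $D-D(\rho)$, where $\rho$ is a scale at which $T$ has bounded geometry. This creates an error term, which depends on the geometry of $f$ at scale $\rho$. By transporting the Liouville measure, we bound the error by the recent increments of $D$. The resulting recursion is contracting.

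Finally, the orbit of a wandering interval must approach the critical points. The a priori bounds show that, at a sequence of closest approaches, its hyperbolic length is multiplied by about $\kappa$ or more. They also give an upper bound for this hyperbolic length, and the two estimates contradict each other.

\section{Background and Preliminaries}\label{sec:prelim}

The letter $C$ denotes positive constants, which may change from line to line. Up to Section~\ref{sec:main} they depend only on $T$ and $f$. We write $x\asymp y$ if $1/C\le x/y\le C$.

\subsection{Interval exchange maps and good scales}

Let $d=|\A|\geq2$. Let $\CC$ and $\V$ be the sets of endpoints in $(0,1)$ of the intervals $I_a$ and $T(I_a)$ respectively. That $T$ has \emph{no connections} means that $T^k(v)\notin\CC$ for all $v\in\V$ and $k\geq0$. It implies that $T$ is minimal \cite{Kea}. We refer to \cite{Via} for the Rauzy-Veech algorithm.

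Let $\PP_m$ be the partition of $[0,1)$ into intervals by the points $T^{-k}(c)$ with $c\in\CC$ and $0\le k<m$. We say that $T$ is of \emph{bounded type} if the intervals of $\PP_m$ have length $\asymp1/m$.

\begin{defn}
Let $K\geq 1$ be an integer. A number $\rho>0$ is a \emph{$K$-good scale} if, for some integer $q\geq1$, all intervals of $\PP_{3q}$ have length at least $20\rho$ and all intervals of $\PP_{Kq}$ have length at most $\rho/2$.
\end{defn}

Counting intervals gives $1/(dK)\le q\rho\le1$. The points
\begin{equation}\label{eq:separated}
T^{-k}(c)\quad(c\in\CC,\ 0\le k<2q),\qquad T^k(v)\quad(v\in\V,\ 0\le k<q),\qquad 0,\ 1
\end{equation}
are distinct, and they are the endpoints of the intervals $T^q(P)$ with $P\in\PP_{3q}$. Hence they are $20\rho$-separated.

\begin{defn}\label{def:D}
The map $T$ satisfies \textup{(D)} if there are $K$, $\eps_0>0$ and $K$-good scales $(\rho_i)_{i\geq1}$ with $\rho_{i+1}\le\rho_i/2$ such that, for every fixed $L\geq1$,
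$$\sum_{i\le n}(\rho_i/\rho_{i+L})^{\eps_0}=O(n).$$
We write $q_i$ for the integer associated with $\rho_i$.
\end{defn}

Note that (D) implies $\log(1/\rho_n)\asymp n$. It also implies that $T$ is uniquely ergodic. Indeed, by Boshernitzan's criterion \cite{Vee}, a minimal i.e.m.\ is uniquely ergodic if $m\min_{P\in\PP_m}|P|$ does not tend to zero.

\begin{lem}
Maps of bounded type satisfy \textup{(D)}, with $\rho_{i+1}=\rho_i/2$. Maps that are periodic under Rauzy-Veech renormalization are of bounded type. Almost every i.e.m.\ satisfies \textup{(D)}.
\end{lem}

\begin{proof}
For a map of bounded type, all small scales are $K$-good for a fixed $K$. This proves the first statement.

Fix a loop $\tau$ with positive matrix in the Rauzy diagram of $T$. Let $T_*$ be the i.e.m.\ with path $\tau\tau\tau\ldots$. Choose $\eps>0$ and $N$ so that the intervals of $\PP_2(T_*)$ are longer than $20\eps$ and those of $\PP_N(T_*)$ are shorter than $\eps/4$. Since $T_*$ has no connections, these inequalities persist near $T_*$. So there is $m\geq 1$ such that they hold for all maps whose path begins with $\tau^m$.

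Consider an occurrence of $\tau^{m+1}$ far enough in the path of $T$. Let $T'\colon I'\to I'$ be the induced map obtained after the first copy of $\tau$. By positivity, its return times $r_a$ are comparable to each other. We claim that $\rho=\eps|I'|$ is a good scale, with $q=\lfloor\min_a r_a/3\rfloor$ and a uniform $K$.

An orbit segment of length $3q$ meets at most two consecutive towers over $I'$. Hence every interval of $\PP_{3q}$ contains a translate of an interval of $\PP_2(T')$, and has length at least $20\rho$. Next, an interval of length $\rho/2$ contains an interval of length $\rho/4$ that lies in one floor of a tower. After at most $N$ returns to $I'$, the image of the latter has a discontinuity of $T'$ in its interior. Every discontinuity of $T'$ is mapped into $\CC$ before it returns to $I'$. So it suffices to take $Kq\geq(N+2)\max_a r_a$, and the claim follows. If $T=T_*$, these good scales form a geometric sequence, so $T$ is of bounded type.

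For the last statement we use the following result of Avila, Gou\"ezel and Yoccoz \cite[Section 4]{AGY} (see also \cite{Buf}). Any finite path is contained in a loop $\tau_*$, whose occurrences cannot overlap, with two properties. First, the first return map of the renormalization to the simplex defined by $\tau_*$ is a uniformly expanding Markov map with full branches and bounded distortion. Second, let $\varrho$ be the ratio between the lengths of the inducing intervals at two consecutive returns. Then $\log\varrho$ has uniformly bounded oscillation on the branches, and $\varrho^{\eps_0}$ is integrable for some $\eps_0>0$.

By bounded distortion, the product of $L$ consecutive values of $\varrho^{\eps_0}$ is integrable for every $L$. We apply this to the path $\tau^{m+1}$. Each return gives a good scale, comparable to the length of the inducing interval. By positivity, this scale is at most half of the previous one. Condition (D) then follows from the ergodic theorem.
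\end{proof}

\subsection{Extensions}

The measure $\nu$ has full support, and $H=h^{-1}$ is defined outside a countable set. If $A$ is an interval contained in the interior of some $I_a$, then $f$ maps $h^{-1}(A)$ onto $h^{-1}(TA)$.

Each $c\in\CC$ corresponds to two inner ends, $c^-$ on its left and $c^+$ on its right. For an end $e$ of $J_a$ and $s\le|I_a|/2$, put
$$U_e(s)=\{x\in J_a;\ |h(x)-h(e)|\le s\},\qquad \tilde u_e(s)=|f(U_e(s))|.$$
Thus $u_e(s)=|U_e(s)|$. On $U_e(|I_a|/2)$ we have
\begin{equation}\label{eq:power}
f'(x)\asymp|x-e|^{\kappa_e-1},\qquad|f(x)-f(e)|\asymp|x-e|^{\kappa_e}.
\end{equation}
By irreducibility, each of the ends $0$ and $1$ is the image of an inner end $e$, and is itself mapped to a point over $\V$. In this case $u_{f(e)}=\tilde u_e$.

Extensions with prescribed orders exist over every $T$. See \cite{MP1,MP2} for realization theorems in finite-dimensional families. For completeness we give a direct argument. Let $(\Omega_T,S)$ be the subshift coding $T$, with its natural order, and choose increasing homeomorphisms $F_a$ of $[0,1]$. To a probability measure $m$ on $\Omega_T$ associate the measure $m'$ defined by
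$$m'(SE)=m([a])\,F_a\bigl(m(E)/m([a])\bigr)$$
for every clopen initial segment $E$ of a cylinder $[a]$. The map $m\mapsto m'$ is continuous, so it has a fixed point. This fixed point has full support by minimality. Its distribution function gives an extension without holes whose branches are rescaled copies of the $F_a$.

\subsection{Cross-ratios}

For $x<y$ in the interior of the same $J_a$, put
$$b(x,y)=\log\frac{(f(y)-f(x))^2}{(y-x)^2f'(x)f'(y)}.$$
This quantity is additive under composition. Let $W$ be a closed interval in the interior of an interval $Z$, and let $Z^-,Z^+$ be the components of $Z\setminus W$. The \emph{hyperbolic length} of $W$ in $Z$ is
$$\ell(W,Z)=\log\Bigl(1+\frac{|W|}{|Z^-|}\Bigr)+\log\Bigl(1+\frac{|W|}{|Z^+|}\Bigr).$$
The next lemma is classical.

\begin{lem}\label{lem:cross}
Let $x<y$ be interior to $J_a$, and let $W\subset Z\subseteq J_a$ be as above.
\begin{enumerate}[label=\textup{(\roman*)}]
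\item We have $b(x,y)\geq-C(y-x)^2$, and therefore
$$\frac{f'(x)f'(y)}{(f(y)-f(x))^2}\le\frac1{(y-x)^2}+C.$$
\item If $x,y\in U_e(|I_a|/2)$, then $b(x,y)\geq(\kappa_e-1)\bigl|\log|y-e|-\log|x-e|\bigr|-C$.
\item We have $\ell(fW,fZ)\geq\ell(W,Z)-C|W|$.
\end{enumerate}
\end{lem}

\begin{proof}
Each branch of $f$ is a composition of three $C^3$ diffeomorphisms of compact intervals and two power maps, all of them Lipschitz. For a diffeomorphism, Taylor's formula gives $b=O((y-x)^2)$. For a power map of order $\kappa_e$ we have $b\geq0$, because $\sinh(\kappa_et)\geq\kappa_e\sinh t$ for $t\geq0$. This proves (i).

For (ii), let $s<t$ be the distances from $e$ to the two points. By \eqref{eq:power}, $f(y)-f(x)\asymp t^{\kappa_e}-s^{\kappa_e}\geq t^{\kappa_e-1}(t-s)$, and (ii) follows.

Finally, integration gives
$$\ell(W,Z)-\ell(fW,fZ)=\int_Z\int_W\Bigl(\frac{f'(x)f'(y)}{(f(y)-f(x))^2}-\frac1{(y-x)^2}\Bigr)\,dy\,dx,$$
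so (iii) follows from (i).
\end{proof}

\section{The total distortion at a fixed scale}\label{sec:balance}

From here to the end of Section~\ref{sec:main}, $T$ and $f$ satisfy the hypotheses of Theorem~\ref{thm:A}. Thus $\kappa>2$. Put $\varphi=\log f'\circ H$. This function is bounded from above. We begin with an analogue of a theorem of Przytycki \cite{Prz}.

\begin{lem}\label{lem:lyapunov}
We have $\int_0^1\varphi\geq0$. In particular, $\varphi$ is integrable, and the functions $\log u_e$ and $\log\tilde u_e$ are integrable near $0$.
\end{lem}

\begin{proof}
Let $\varphi^*(\xi)\in[-\infty,\infty)$ be the maximum of $\log f'$ over the points of the intervals $J_a$ that lie in $h^{-1}(\xi)$. This function is upper semicontinuous, and it equals $\varphi$ almost everywhere. Suppose that $\int\varphi<0$. Then some continuous function $\psi\geq\varphi^*$ has negative integral. By unique ergodicity, there is $n$ such that all Birkhoff sums of $\psi$ of length $n$ are at most $-1$.

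The image by $h$ of an orbit of $f$ is an orbit of $T$, or a one-sided limit of such orbits. Hence $(f^n)'\le1/2$ on all branches of $f^n$. This is impossible, because the images of these branches cover $[0,1]$. The last statement follows from \eqref{eq:power}.
\end{proof}

For $0<r\le\rho_1$, let $E_r$ be the set of $\xi$ such that $[\xi,\xi+r]$ lies in the interior of some $I_a$. For almost every $\xi\in E_r$ we define $B_r(\xi)=b(H(\xi),H(\xi+r))$.

\begin{prop}\label{prop:balance}
For $0<r\le\rho_1$,
$$\int_{E_r}B_r\le\sum_{c\in\CC}\int_0^r\log\frac{\nu([c-s,c+r-s])^2}{u_{c^-}(s)\,u_{c^+}(r-s)}\,ds+Cr.$$
\end{prop}

\begin{proof}
Put $\Phi(\xi)=\log\nu([\xi,\xi+r])$, which is bounded on $[0,1-r]$. Then
$$B_r(\xi)=2\Phi(T\xi)-2\Phi(\xi)-\varphi(\xi)-\varphi(\xi+r).$$
Up to endpoints, $E_r$ is obtained from $[0,1-r]$ by removing the intervals $[c-r,c]$ with $c\in\CC$. Likewise, $T(E_r)$ is obtained by removing the intervals $[v-r,v]$ with $v\in\V$. Therefore
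\begin{equation}\label{eq:first}
\int_{E_r}(\Phi\circ T-\Phi)=\sum_{c\in\CC}\int_0^r\Phi(c-s)\,ds-\sum_{v\in\V}\int_0^r\Phi(v-s)\,ds.
\end{equation}
Let $e$ be an end of $J_a$. By \eqref{eq:power}, at the point of $I_a$ at distance $s$ from $h(e)$ we have $\varphi=\log\tilde u_e(s)-\log u_e(s)+O(1)$. Summing over all ends, we get
\begin{equation}\label{eq:second}
-\int_{E_r}\bigl(\varphi(\xi)+\varphi(\xi+r)\bigr)d\xi=-2\int_0^1\varphi+\sum_e\int_0^r(\log\tilde u_e-\log u_e)+O(r).
\end{equation}
In the last sum, the terms $\log u_e$ of the ends $0$ and $1$ cancel the terms $\log\tilde u_e$ of the ends mapped to $0$ and $1$. The remaining functions $\tilde u_e$ come in pairs $\tilde u_v^-,\tilde u_v^+$, one pair for each $v\in\V$. They satisfy $\nu([v-s,v+t])=\tilde u^-_v(s)+\tilde u^+_v(t)$.

We add twice \eqref{eq:first} to \eqref{eq:second}. The contribution of $v\in\V$ is
$$-\int_0^r\log\frac{(\tilde u_v^-(s)+\tilde u_v^+(r-s))^2}{\tilde u_v^-(s)\,\tilde u_v^+(r-s)}\,ds\le0 .$$
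The term $-2\int\varphi$ is nonpositive by Lemma~\ref{lem:lyapunov}. The contribution of $\CC$ is the one in the statement.
\end{proof}

\section{Geometry at good scales}\label{sec:liouville}

We define the increments of the depth, and a weighted sum of the recent ones, by
$$R_j=D(\rho_{j+1})-D(\rho_j)\geq0,\qquad Y_i=1+\sum_{j=1}^{i+1}2^{j-i}R_j .$$
The goal of this section is to control the geometry of $f$ at scale $\rho_i$ in terms of $Y_i$.

\subsection{The Liouville measure}

Extend $h$ to $\R$ by $h(x+1)=h(x)+1$, and extend $\nu$ periodically. Consider the space of pairs of real numbers $x<y$, modulo simultaneous integer translations. On this space put
$$\Lambda=\frac{dx\,dy}{(y-x)^2},\qquad\Delta(x,y)=h(y)-h(x).$$
The measure $\Lambda$ is the Liouville measure of hyperbolic geometry (see \cite{Bon}). Since $h$ is uniformly continuous, $\Lambda(\Delta>r)$ is finite for every $r>0$. The branches of $f$ preserve $\Delta$.

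\begin{lem}\label{lem:transport}
We have $\rho_i\,\Lambda(\Delta>\rho_i/2)\le CY_i$ for all $i\geq1$.
\end{lem}

\begin{proof}
For $j\geq2$ let $\Pi_j=\{\rho_j/2<\Delta\le\rho_{j-1}/2\}$. Let $\Pi_j^0$ be the set of pairs in $\Pi_j$ such that $[x,y]$ contains an endpoint $w$ of some $J'_a$. Every other pair in $\Pi_j$ has a preimage in $\Pi_j$ under a branch of $f$. Let $\Pi_j^{k+1}$ be the set of those whose preimage is in $\Pi^k_j$.

No pair of $\Pi_j$ can be pulled back $Kq_j$ times, since the intervals of $\PP_{Kq_j}$ have length at most $\rho_j/2$. So the sets $\Pi^k_j$ with $0\le k\le Kq_j$ form a partition of $\Pi_j$. By Lemma~\ref{lem:cross}(i),
$$\Lambda(\Pi_j^{k+1})\le\Lambda(\Pi^k_j)+C\operatorname{Leb}(\Pi_j^k).$$
As $\operatorname{Leb}(\Pi_j)\le1$, we obtain $\Lambda(\Pi_j^k)\le\Lambda(\Pi^0_j)+C$ for all $k$.

For a pair in $\Pi_j^0$, one of the numbers $h(y)-h(w)$ and $h(w)-h(x)$ lies in $(\rho_{j+2},\rho_{j-1}]$. Suppose it is the first. Then $x\le w$ and $\tilde u_e(\rho_{j+2})<y-w\le\tilde u_e(\rho_{j-1})$, where $e$ is the left end mapped to $w$. These conditions define a set of measure $\log\bigl(\tilde u_e(\rho_{j-1})/\tilde u_e(\rho_{j+2})\bigr)$. The other case is symmetric. By \eqref{eq:power}, we conclude that
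\begin{equation}\label{eq:layer}
\Lambda(\Pi_j^k)\le C(1+R_{j-1}+R_j+R_{j+1}).
\end{equation}
Since $q_j\le1/\rho_j$ and $\rho_i/\rho_j\le2^{j-i}$, the lemma follows by summing over $k$ and over $2\le j\le i$.
\end{proof}

\begin{lem}\label{lem:mean}
For $0<r<r'$,
$$\int_0^1\log\frac{\nu([\zeta-r'/2,\zeta+r'/2])}{\nu([\zeta-r/2,\zeta+r/2])}\,d\zeta\le r'\,\Lambda(\Delta>r).$$
\end{lem}

\begin{proof}
By periodicity, we may replace the integrand by the logarithm of $\nu([\zeta,\zeta+r'])/\nu([\zeta,\zeta+r])$. For almost every $\zeta$, this logarithm equals
$$\int_{-\infty}^{H(\zeta)}\int_{H(\zeta+r)}^{H(\zeta+r')}\frac{dy\,dx}{(y-x)^2}.$$
A given pair belongs to this domain only if $\Delta>r$, and then only for a set of $\zeta\in\R$ of measure at most $r'$. We conclude by Fubini's theorem.
\end{proof}

\subsection{Comparison of nearby intervals}

\begin{lem}\label{lem:ratios}
Let $\rho=\rho_i$, $q=q_i$ and $z\in\V\cup T^{-q}(\CC)$. Every open interval $A\subset[z-10\rho,z+10\rho]$ of length $\rho$ satisfies
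$$\nu(A)\geq\exp(-CY_i)\,\nu([z-10\rho,z+10\rho]).$$
\end{lem}

\begin{proof}
Let $A_0\subset(z-15\rho,z+15\rho)$ be a closed interval of length $\rho$. Let $A_-$ and $A_+$ be the adjacent open intervals of length $\rho$, and let $\hat A$ be the union of the three. The points \eqref{eq:separated} are $20\rho$-separated. Hence the sets $T^k(\hat A)$ with $0\le k<q$ are pairwise disjoint intervals that avoid $\CC$. Put $\ell_k=\ell(h^{-1}(T^kA_0),h^{-1}(T^k\hat A))$. By disjointness and Lemma~\ref{lem:cross}(iii), we have $\ell_k\geq\ell_0-C$.

For each $k$, one of the two intervals $T^k(A_\pm)$, which we call $A^k$, satisfies
$$\log\frac{\nu(A^k\cup T^kA_0)}{\nu(A^k)}\geq\frac{\ell_k}2 .$$
Apply Lemma~\ref{lem:mean} with $r=\rho/2$ and $r'=4\rho$. The integrand is nonnegative, and it is at least $\ell_k/2$ on the middle half of $A^k$. With Lemma~\ref{lem:transport} this gives $q\rho\,(\ell_0-C)/4\le CY_i$.

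Since $q\rho\asymp1$, we obtain $\ell_0\le CY_i$. Thus $\nu(A_0)\le\exp(CY_i)\nu(A_\pm)$. Starting from $A$, we use this inequality at most twenty times in each direction to cover $[z-10\rho,z+10\rho]$.
\end{proof}

\begin{cor}\label{cor:ratios}
Let $e$ be an inner end. Every open interval $A\subset h(U_e(10\rho_i))$ of length $\rho_i$ satisfies $\nu(A)\geq\exp(-CY_i)\,u_e(10\rho_i)$.
\end{cor}

\begin{proof}
One of the maps $f$ and $f^2$ sends $e$ to a point over $\V$. By \eqref{eq:power}, its derivative on $U_e(10\rho_i)$ is at most $C$ times its mean slope on this interval. The corollary follows by pulling back Lemma~\ref{lem:ratios}.
\end{proof}

\section{A priori bounds}\label{sec:bounds}

\subsection{The main inequality}

The next proposition is the step that requires $\kappa>2$.

\begin{prop}\label{prop:local}
For every integer $p\geq1$ there is $C_p$ such that, for all $i\geq1$ and $0<r\le\rho_i$,
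$$D(r)-D(\rho_i)\le C_p\bigl(Y_i+(\rho_i/r)^{1/p}\bigr).$$
\end{prop}

\begin{proof}
Write $\rho=\rho_i$, $q=q_i$, $Y=Y_i$ and $G=D-D(\rho)$. Let $0<r\le t\le\rho$. We split $E_r$ into three parts:
\begin{enumerate}[label=(\alph*)]
\item the intervals $(T^{-k}c-r,T^{-k}c)$ with $c\in\CC$ and $1\le k\le q$;
\item the intervals $(c,c+t)$ and $(c-r-t,c-r)$ with $c\in\CC$;
\item the rest.
\end{enumerate}
The intervals in (a) and (b) are pairwise disjoint and lie in $E_r$, because the points \eqref{eq:separated} are $20\rho$-separated. We bound the integral of $B_r$ over each part from below.
\smallbreak

\emph{Part} (a). Fix $c\in\CC$. Put $z=T^{-q}(c)$ and $Q=\nu([z-10\rho,z+10\rho])$. Let $g$ be the inverse of the diffeomorphism
$$f^q\colon h^{-1}((z-10\rho,z+10\rho))\to h^{-1}((c-10\rho,c+10\rho)).$$
The intermediate images are pairwise disjoint. Hence, by Lemma~\ref{lem:cross}(i), any $x<y$ in the domain of $g$ satisfy
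\begin{equation}\label{eq:chain}
\log\frac{(y-x)^2g'(x)g'(y)}{(g(y)-g(x))^2}=\sum_{k=0}^{q-1}b\bigl(f^kg(x),f^kg(y)\bigr)\geq-C.
\end{equation}

Let $y$ satisfy $c<h(y)\le c+\rho$, and put $u=u_{c^+}(10\rho)$. By the mean value theorem and Corollary~\ref{cor:ratios}, there is $y'\in h^{-1}((c+2\rho,c+3\rho))$ with $g'(y')\le\exp(CY)Q/u$. We have $y'-y\le u$, and $g(y')-g(y)\geq\exp(-CY)Q$ by Lemma~\ref{lem:ratios}. Corollary~\ref{cor:ratios} also gives $u\le\exp(CY)u_{c^+}(\rho)$. So \eqref{eq:chain}, applied to the pair $(y,y')$, yields
$$g'(y)\geq\exp(-CY)\,Q/u_{c^+}(\rho).$$
In the same way, $g'(x)\geq\exp(-CY)\,Q/u_{c^-}(\rho)$ if $c-\rho\le h(x)<c$.

Now take $x=H(c-s)$ and $y=H(c+r-s)$ with $0<s<r$. Since $g(y)-g(x)\le Q$, the equality in \eqref{eq:chain} gives
$$\sum_{k=1}^qB_r(T^{-k}c-s)\geq\log\frac{\nu([c-s,c+r-s])^2}{u_{c^-}(\rho)\,u_{c^+}(\rho)}-CY.$$
We integrate over $s$, sum over $c$, and subtract the result from Proposition~\ref{prop:balance}. The numerators cancel, and we are left with
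\begin{equation}\label{eq:bc}
\int_{\text{(b)}}B_r+\int_{\text{(c)}}B_r\le\int_0^rG+CYr.
\end{equation}

\emph{Part} (b). By Lemma~\ref{lem:cross}(ii) and the monotonicity of $G$,
\begin{align*}
\int_{\text{(b)}}B_r&\geq(\kappa-1)\int_0^t\bigl(G(s)-G(s+r)\bigr)\,ds-Ct\\
&\geq(\kappa-1)\Bigl(\int_0^rG-rG(t)\Bigr)-Ct.
\end{align*}

\emph{Part} (c). By Lemma~\ref{lem:cross}(i) we have $B_r(\xi)\geq-C\nu([\xi,\xi+r])$. Hence the integral over this part is at least $-Cr$.
\smallbreak

We insert the last two bounds in \eqref{eq:bc}. The integral $\int_0^rG$ is finite by Lemma~\ref{lem:lyapunov}, so
$$(\kappa-2)\,G(r)\le\frac{\kappa-2}r\int_0^rG\le(\kappa-1)\,G(t)+C\Bigl(Y+\frac tr\Bigr).$$
Divide the range of scales between $\rho$ and $r$ into $p$ steps of equal ratio. The proposition follows by applying the last inequality at each step, starting from $G(\rho)=0$.
\end{proof}

\subsection{Growth of the depth}

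\begin{prop}\label{prop:growth}
We have $\sum_{i\le n}Y_i=O(n)$ and $D(\rho_n)=O(n)$. Moreover, $R_n=O(n^\eps)$ for every $\eps>0$. If $T$ is of bounded type, then $R_n$ and $Y_n$ are bounded.
\end{prop}

\begin{proof}
Fix $p\geq1/\eps_0$, and then an integer $L\geq4+8C_p$. Put $N_i=(\rho_i/\rho_{i+L})^{1/p}\geq1$. By (D),
$$\sum_{i\le n}N_i=O(n)\qquad\text{and}\qquad N_n=O(n^{1/(p\eps_0)}).$$
Proposition~\ref{prop:local} gives
\begin{equation}\label{eq:block}
R_i+\dots+R_{i+L-1}\le C_p(Y_i+N_i).
\end{equation}
For $k>i$ we have $Y_k\le1+2^{i-k}Y_i+\sum_{j=i}^{k+1}2^{j-k}R_j$. Summing over $k$, we get
$$\sum_{k=i+1}^{i+L-2}Y_k\le(L-2)+Y_i+4C_p(Y_i+N_i).$$
By the choice of $L$, some $k$ with $i<k<i+L$ satisfies $Y_k\le Y_i/2+2N_i$.

We thus obtain indices $1=i_0<i_1<\cdots$, with gaps smaller than $L$, such that $Y_{i_{m+1}}\le Y_{i_m}/2+2N_{i_m}$. Consequently,
$$\sum_{i_m\le n}Y_{i_m}\le2Y_1+4\sum_{i\le n}N_i,\qquad\max_{i_m\le n}Y_{i_m}\le Y_1+4\max_{i\le n}N_i.$$
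Now \eqref{eq:block}, applied at the indices $i_m$, gives $\sum_{j\le n}R_j=O(n)$ and $R_n=O(n^{1/(p\eps_0)})$. The first estimate implies the bounds on $D(\rho_n)$ and $\sum_{i\le n}Y_i$. In the second, $p$ can be taken arbitrarily large. If $T$ is of bounded type, then $N_i$ is constant, so $R_n$ and $Y_n$ are bounded.
\end{proof}

By Proposition~\ref{prop:growth}, there is $C_0$ such that the set $\G=\{i;\ Y_i\le C_0\}$ contains at least three quarters of $\{1,\dots,n\}$ for every $n$. By Corollary~\ref{cor:ratios}, for $i\in\G$ and every inner end $e$,
\begin{equation}\label{eq:good}
\nu(A)\geq u_e(10\rho_i)/C\quad\text{for every open interval }A\subset h(U_e(10\rho_i))\text{ of length }\rho_i .
\end{equation}
In particular, $u_e(\rho_{i-1})\geq(1+1/C)\,u_e(\rho_i)$ for $i\in\G$ with $i\geq2$. Together with $D(\rho_n)=O(n)$, this gives
\begin{equation}\label{eq:exp}
\exp(-Cn)\le u_e(\rho_n)\le C\exp(-n/C).
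\end{equation}

\subsection{Proof of Theorem~\ref{thm:B}}

The first statement follows from \eqref{eq:exp} and $\log(1/\rho_n)\asymp n$.

Assume that $T$ is of bounded type. The upper bound in \eqref{eq:doubling} holds because $R_n$ is bounded. Since $Y_n$ is bounded, \eqref{eq:good} holds for all $i$. Taking $s/2<\rho_i\le s$ gives the lower bound.

Finally, let $x_0<y_0$ satisfy $\Delta(x_0,y_0)>\rho_n/2$. The pairs with $x_0-1<x<x_0$ and $y>y_0$ have Liouville measure at least $-\log(y_0-x_0)$. They lie in the union of $\{\Delta>\rho_1/2\}$ and of the sets $\Pi_j^k$ with $j\le n$ and $k\le Kq_j$. If one of them lies in $\Pi^k_j$, then the $k$-th iterate of an endpoint of some $T(I_a)$ is within $\rho_j$ of $h(x_0)$, modulo $1$. Since $T$ is of bounded type, for each $j$ this happens for at most $C$ values of $k$. By \eqref{eq:layer} we get $-\log(y_0-x_0)\le Cn$. Hence $h$ is H\"older continuous.\qed

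\section{Proof of the main Theorem}\label{sec:main}

We prove the following more precise form of Theorem~\ref{thm:A}.

\begin{thm}\label{thm:fibres}
Under the hypotheses of Theorem~\ref{thm:A}, every fibre of $h$ that is not a point is mapped by some $f^k$, $k\geq0$, onto the closure of a hole.
\end{thm}

A wandering interval lies in a fibre of $h$ and never enters a hole, so it cannot exist. If there are no holes, then $h$ is injective, and it is therefore a conjugacy. Thus Theorem~\ref{thm:fibres} implies Theorem~\ref{thm:A}.

\begin{proof}
By \eqref{eq:exp}, we have $u_e(0)=0$ for every inner end. So the fibres over $0$ and $1$ are points, and the fibre over $c\in\CC$ is a point or the closure of a hole. Every other fibre is mapped homeomorphically onto a fibre. It is thus enough to exclude an atom $\xi$ of $\nu$ whose forward orbit $\xi_k=T^k(\xi)$ avoids $\CC\cup\{0\}$.

Assume that $\xi$ is such an atom. Let $P_k$ be the interior of the interval of $\PP_k$ that contains $\xi$, and put
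$$W_k=h^{-1}(\xi_k),\qquad Z_k=h^{-1}(T^kP_k),\qquad\ell_k=\ell(W_k,Z_k).$$
Then $W_{k+1}=f(W_k)$ and $Z_{k+1}=f(Z_k')$, where $Z'_k=h^{-1}(T^kP_{k+1})\subseteq Z_k$. The intervals $W_k$ are pairwise disjoint, so Lemma~\ref{lem:cross}(iii) gives
\begin{equation}\label{eq:monotone}
\ell_{k'}\geq\ell_k-C\qquad\text{for all }k'\geq k.
\end{equation}
The same lemma gives $\ell_k\geq\ell(W_0,h^{-1}(P_k))-C$. Since $P_k$ shrinks to $\xi$, it follows that $\ell_k\to\infty$.

Let $k(i)$ be the first $k\geq0$ such that $\operatorname{dist}(\xi_k,\CC)<2\rho_i$. This sequence is nondecreasing and tends to infinity. We claim that there is an integer $C_1$ such that, for all large $i\in\G$,
\begin{enumerate}[label=(\roman*)]
\item $k(i')>k(i)$ whenever $i'\geq C_1i$;
\item $\ell_{k(i)}\le C_\eps\,i^\eps$ for every $\eps>0$;
\item $\ell_{k(i)+1}\geq\kappa\,\ell_{k(i)}-C$.
\end{enumerate}

Write $k=k(i)$ and $\rho=\rho_i$. By the choice of $k$, the interval $T^k(P_k)$ contains $(\xi_k-2\rho,\xi_k+2\rho)$. By symmetry, we may assume that $\xi_k=c+s$ with $c\in\CC$ and $0<s<2\rho$. Put $e=c^+$, and define $n$ by $\rho_{n+1}<s\le\rho_n$.

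For large $i$ we have $\ell_k\geq\log4$. So $W_k$ is at least as long as one of the components of $Z_k\setminus W_k$. Each of the intervals $(\xi_k-2\rho,\xi_k)$ and $(\xi_k,\xi_k+2\rho)$ contains an open interval of length $\rho$ that lies on one side of $c$. By \eqref{eq:good} and \eqref{eq:exp}, we obtain
$$\exp(-Ci)\le|W_k|\le u_e(\rho_n)\le C\exp(-n/C).$$
Hence $n+2\le C_1i$ for a suitable $C_1$. If $i'\geq C_1i$, then $2\rho_{i'}\le\rho_{n+1}<s$. This proves (i).

Since $c\in T^k(P_k)$ and $u_e(0)=0$, the left endpoint of $Z'_k$ is $e$. Write $W_k=[e+x_1,e+x_2]$. The right component of $Z'_k\setminus W_k$ contains $h^{-1}((\xi_k,\xi_k+\rho))$. By \eqref{eq:good}, its length is at least $|W_k|/C$. Therefore
\begin{equation}\label{eq:onesided}
\ell_k\le\ell(W_k,Z'_k)\le\log(x_2/x_1)+C.
\end{equation}
Now $u_e(\rho_{n+1})\le x_1<x_2\le u_e(\rho_n)$, so $\log(x_2/x_1)\le R_n$. Since $n\le C_1i$, Proposition~\ref{prop:growth} gives (ii). Moreover, by \eqref{eq:power},
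$$\ell_{k+1}\geq\log\frac{f(e+x_2)-f(e)}{f(e+x_1)-f(e)}\geq\kappa\log\frac{x_2}{x_1}-C.$$
Together with \eqref{eq:onesided}, this gives (iii). The claim is proved.

The set $\G$ meets $(m,2m]$ for every $m\geq1$. So we can choose large indices $i_j\in\G$ with $C_1i_j\le i_{j+1}\le2C_1i_j$. By (i), (iii) and \eqref{eq:monotone}, for large $j$ we have
$$\ell_{k(i_{j+1})}\geq\kappa\,\ell_{k(i_j)}-C\geq2\,\ell_{k(i_j)}.$$
Thus $\ell_{k(i_j)}\geq2^j/C$. On the other hand, (ii) gives $\ell_{k(i_j)}=O((2C_1)^{\eps j})$ for every $\eps>0$. This is a contradiction.
\end{proof}

\section{Self-similar maps and orders close to one}\label{sec:example}

In this section we prove Theorem~\ref{thm:C}. As in \cite{CG,BHM,CGM}, we blow up the orbit of a minimal sequence. The new difficulty is that $\log f'$ is unbounded and depends on the measure being constructed. Its singular part can change the growth rate of the Birkhoff sums. We therefore include this rate among the unknowns of a fixed point problem.

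\subsection{Birkhoff sums along a minimal sequence}

The towers of level $m$ of $T$ have bases $\theta^{-m}I_a$ and heights $\asymp\theta^m$. We index $M$ so that the tower $a$ of level $m+1$ passes $M_{a,b}$ times through the tower $b$ of level $m$. An orbit segment of length $\theta^m$ visits an interval of length $\theta^{-m}$ at most $C$ times. An orbit segment of length $C\theta^m$ visits it at least once.

A sequence $\omega\in\Omega_T$ codes an orbit $(\xi_k)_{k\in\Z}$ of $T$ or of its left-continuous version. We regard $\xi_k$ as a point of $\overline{I_{\omega_k}}$, and we consider functions $g$ on the disjoint union of the intervals $\overline{I_a}$. Define $S_kg$ by $S_0g=0$ and $S_{k+1}g-S_kg=g(\xi_k)$. Let $n(k)$ be the least $n\geq0$ with $|k|\le\theta^n$.

By \cite[formula (1.2)]{BHM}, there are a vector $\gamma$ with $M\gamma=\beta\gamma$, viewed as a step function, and a sequence $\omega\in\Omega_T$ such that
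\begin{equation}\label{eq:BHM}
\liminf_{|k|\to\infty}\beta^{-n(k)}S_k\gamma>0.
\end{equation}
We fix $\gamma$ and $\omega$. The sum of $\gamma$ along the tower $a$ of level $m$ is $\beta^m\gamma_a$. Hence its sum along any orbit segment of length $O(\theta^n)$ is $O(\beta^n)$.

Fix $\sigma\in(1,\beta)$ larger than the moduli of the eigenvalues other than $\theta$ and $\beta$. Let $\|g\|$ be the sum of the supremum norm and the total variation of $g$. We say that $g$ has \emph{level $j$} if it vanishes at all points at distance at least $\theta^{-j}$ from the endpoints of the $I_a$. The following lemma is a scaled form of the usual expansion of Birkhoff sums (compare \cite{For}).

\begin{lem}\label{lem:expansion}
There is a linear functional $\mathcal L$ on functions of bounded variation with the following properties. If $g$ has level $j$, then $|\mathcal Lg|\le C\beta^{-j}\|g\|$ and
$$\Bigl|S_kg-k\int g-(\mathcal Lg)\,S_k\gamma\Bigr|\le C\sigma^{n(k)-j}\|g\|\qquad\text{whenever }n(k)\geq j.$$
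Moreover, $\mathcal L$ is continuous for the $L^1$ norm on the set $\{\|g\|\le1\}$.
\end{lem}

\begin{proof}
Let $\|g\|\le1$. Consider the sum of $g-\int g$ along the tower $a$ of level $m$, and let $V_a^m$ be its mean over the base. The sum differs from $V^m_a$ by at most $1$, so $V^{m+1}=MV^m+O(1)$. We have $\sum_a|I_a|V^m_a=0$, so $V^m$ has no component along the Perron-Frobenius direction. Also $V^j=O(1)$, because $g$ has level $j$.

The eigenvalue $\beta$ is simple, since it is conjugate to $\theta$. Let $t_m\gamma$ be the component of $V^m$ along $\gamma$, and put $\mathcal Lg=\lim_m\beta^{-m}t_m$. The recursion gives $|t_m-\beta^m\mathcal Lg|\le C$. This implies the bound on $\mathcal Lg$. It also implies the continuity statement, since each $t_m$ is continuous in $L^1$. Finally, the recursion gives
$$V^m=(\mathcal Lg)\,\beta^m\gamma+O(\sigma^{m-j})\qquad\text{for }m\geq j.$$

An orbit segment of length at most $\theta^n$ splits into $O(1)$ passages through towers of each level between $j$ and $n+C$, and two pieces of length $O(\theta^j)$. On these two pieces, each of the three terms in the statement is $O(1)$. The lemma follows by adding the errors.
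\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

Fix $\eps>0$ smaller than half of the lower limit in \eqref{eq:BHM}, and such that $\sigma<(1-\eps)\beta$ and $(1+\eps)\beta<\theta$. Let $\mathcal K$ be the set of pairs of sequences $t=(t_j)_{j\geq0}$ and $z=(z_k)_{k\in\Z}$ with values in $[-\eps,\eps]$. This set is convex, and it is compact in the product topology. Fix orders $\kappa_e\in[1,1+\eta]$. The constants below depend neither on $\eta$ nor on $(t,z)\in\mathcal K$.

Given $(t,z)\in\mathcal K$, put $\alpha_{-1}=1$ and
$$\alpha_n=\prod_{j=0}^n(1+t_j),\qquad A_n=\alpha_n\beta^n,\qquad y_k=\alpha_{n(k)}S_k\gamma+z_kA_{n(k)}.$$
By \eqref{eq:BHM}, we have $A_{n(k)}/C-C\le y_k\le CA_{n(k)}$. So the numbers $\exp(-y_k)$ are dominated by a fixed summable sequence. Normalize them to obtain weights $w_k$ with sum one. Then $w_k\geq\exp(-CA_{n(k)})$.

Let $h$ be the continuous nondecreasing map that sends Lebesgue measure to the measure with mass $w_k$ at $\xi_k$, and put $W_k=h^{-1}(\xi_k)$. Let $J_a$ and $J'_a$ be the closures of $\bigcup_{\omega_k=a}W_k$ and $\bigcup_{\omega_k=a}W_{k+1}$ respectively. Both families of intervals tile $[0,1]$. On $J_a=[e,e']$ define
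$$F(x)=(x-e)^{\kappa_e-1}(e'-x)^{\kappa_{e'}-1}.$$
For $\zeta\in\overline{I_a}$, define $\psi(\zeta)\geq0$ so that $\exp(-\psi(\zeta))$ is the mean of $F$ on $h^{-1}(\zeta)\cap J_a$. When this set is a point, we take the value of $F$. Since $F$ is unimodal, $\psi$ has at most two intervals of monotonicity in each $\overline{I_a}$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\psi(\xi_k)\le2\eta(1-\log w_k)\le C\eta A_{n(k)}.
\end{equation}

Every open interval of length $\theta^{-j}$ contains a point $\xi_k$ with $n(k)\le j+C$. Hence $\psi\le C\eta A_j$ at all points at distance at least $\theta^{-j}$ from the endpoints of the $I_a$. For a large constant $C_2$, put $m_{-1}=0$ and
$$m_j=C_2\eta A_j,\qquad\psi_j=\min(\psi,m_j)-\min(\psi,m_{j-1})\qquad(j\geq0).$$
Then $\psi=\sum_j\psi_j$, the function $\psi_j$ has level $j$, and $\|\psi_j\|\le C\eta A_j$. We define
$$t'_j=\frac{\mathcal L\psi_j}{\alpha_{j-1}},\qquad z'_k=\frac1{A_{n(k)}}\Bigl(S_k\psi-k\int\psi-\sum_{j\le n(k)}(\mathcal L\psi_j)\,S_k\gamma\Bigr).$$

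By Lemma~\ref{lem:expansion}, we have $|t_j'|\le C\eta$. To bound $z'_k$, write $n=n(k)$. By the same lemma, the functions $\psi_j$ with $j\le n$ contribute at most
$$C\eta\sum_{j\le n}A_j\sigma^{n-j}\le C\eta A_n$$
to the expression in parentheses. The remaining function $\psi^*=\sum_{j>n}\psi_j$ satisfies
$$|k|\int\psi^*\le C\eta\sum_{j>n}A_j\theta^{n-j}\le C\eta A_n.$$
Moreover, $\psi^*$ has level $n$, so the sum $S_k\psi^*$ has at most $C$ nonzero terms. Each of them is at most $C\eta A_n$ by \eqref{eq:jensen}. Therefore $|z'_k|\le C\eta$.

If $\eta$ is small, the map $(t,z)\mapsto(t',z')$ thus sends $\mathcal K$ into itself. It is continuous. Indeed, the weights vary continuously in $\ell^1$. So $\psi$ varies continuously at each $\xi_k$ and at each interior point of the $I_a$. By dominated convergence, $\psi$ and the $\psi_j$ vary continuously in $L^1$.

The Schauder-Tychonoff theorem gives a fixed point. At this point $\alpha_n=1+\sum_{j\le n}\mathcal L\psi_j$, and hence $y_k=S_k\gamma+S_k\psi-k\int\psi$ for all $k$. This means that
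$$w_{k+1}=\exp\Bigl(\int\psi-\gamma_{\omega_k}\Bigr)\int_{W_k}F.$$
Let $f$ be the primitive of $\exp(\int\psi-\gamma_a)F$ on $J_a$ that sends the left endpoint of $J_a$ to that of $J'_a$. The intervals $W_k$ with $\omega_k=a$ have full measure in $J_a$. The corresponding intervals $W_{k+1}$ have full measure in $J_a'$, and they appear in the same order. Hence $f(W_k)=W_{k+1}$ for all $k$, and $f$ is an extension of $T$ without holes.

Near each end $e$, the quantity $|f(x)-f(e)|$ is the product of $|x-e|^{\kappa_e}$ and a positive analytic function. So $f$ has the prescribed orders, and the interior of $W_0$ is a wandering interval.\qed

\begin{thebibliography}{GJSTV95}

\bibitem[AGY06]{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006), 143--211.

\bibitem[Bon88]{Bon} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988), 139--162.

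\bibitem[BHM10]{BHM} X. Bressaud, P. Hubert and A. Maass, \emph{Persistence of wandering intervals in self-similar affine interval exchange transformations}, Ergodic Theory Dynam. Systems 30 (2010), 665--686; arXiv:0801.2088.

\bibitem[Buf06]{Buf} A. I. Bufetov, \emph{Decay of correlations for the Rauzy-Veech-Zorich induction map on the space of interval exchange transformations and the central limit theorem for the Teichm\"uller flow on the moduli space of abelian differentials}, J. Amer. Math. Soc. 19 (2006), 579--623.

\bibitem[CG97]{CG} R. Camelier and C. Guti\'errez, \emph{Affine interval exchange transformations with wandering intervals}, Ergodic Theory Dynam. Systems 17 (1997), 1315--1338.

\bibitem[Cob02]{Cob} M. Cobo, \emph{Piece-wise affine maps conjugate to interval exchanges}, Ergodic Theory Dynam. Systems 22 (2002), 375--407.

\bibitem[CGM15]{CGM} M. Cobo, R. Guti\'errez-Romo and A. Maass, \emph{Wandering intervals in affine extensions of self-similar interval exchange maps: the cubic Arnoux-Yoccoz map}, arXiv:1511.09194.

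\bibitem[Den32]{Den} A. Denjoy, \emph{Sur les courbes d\'efinies par les \'equations diff\'erentielles \`a la surface du tore}, J. Math. Pures Appl. 11 (1932), 333--375.

\bibitem[For02]{For} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002), 1--103.

\bibitem[GU23]{GU} S. Ghazouani and C. Ulcigrai, \emph{A priori bounds for GIETs, affine shadows and rigidity of foliations in genus two}, Publ. Math. IH\'ES 138 (2023), 229--366.

\bibitem[GJSTV95]{GJSTV} J. Graczyk, L. B. Jonker, G. \'Swi\k{a}tek, F. M. Tangerman and J. J. P. Veerman, \emph{Differentiable circle maps with a flat interval}, Comm. Math. Phys. 173 (1995), 599--622.

\bibitem[Kea75]{Kea} M. Keane, \emph{Interval exchange transformations}, Math. Z. 141 (1975), 25--31.

\bibitem[Lev87]{Lev} G. Levitt, \emph{La d\'ecomposition dynamique et la diff\'erentiabilit\'e des feuilletages des surfaces}, Ann. Inst. Fourier 37 (1987), 85--116.

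\bibitem[MP19]{MP1} L. Marchese and L. Palmisano, \emph{Full families of generalized interval exchange transformations}, Nonlinearity 32 (2019), 110--142.

\bibitem[MP26]{MP2} L. Marchese and L. Palmisano, \emph{Higher genus Cherry flows and full families of GIETs}, arXiv:2608.30965.

\bibitem[MMY10]{MMY} S. Marmi, P. Moussa and J.-C. Yoccoz, \emph{Affine interval exchange maps with a wandering interval}, Proc. Lond. Math. Soc. 100 (2010), 639--669.

\bibitem[MSMM90]{MSMM} M. Martens, S. van Strien, W. de Melo and P. Mendes, \emph{On Cherry flows}, Ergodic Theory Dynam. Systems 10 (1990), 531--554.

\bibitem[Pal14]{Pal} L. Palmisano, \emph{Unbounded regime for circle maps with a flat interval}, arXiv:1403.7794.

\bibitem[Prz93]{Prz} F. Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993), 309--317.

\bibitem[\'Swi88]{Swi} G. \'Swi\k{a}tek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988), 109--128.

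\bibitem[Vee87]{Vee} W. A. Veech, \emph{Boshernitzan's criterion for unique ergodicity of an interval exchange transformation}, Ergodic Theory Dynam. Systems 7 (1987), 149--153.

\bibitem[Via06]{Via} M. Viana, \emph{Ergodic theory of interval exchange maps}, Rev. Mat. Complut. 19 (2006), 7--100.

\bibitem[Yoc84]{Yoc} J.-C. Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris S\'er. I Math. 298 (1984), 141--144.

\end{thebibliography}

\end{document}
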